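\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prob}[lem]{Problem}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\ord}{\mathrm{ord}}

\title{Square-root bounds for Hecke nilpotence on Siegel modular forms modulo $p$}
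\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the nilpotence index of the Hecke algebra on mod $p$ Siegel modular forms of large even weight $k$ lies between constant multiples of $\sqrt{k}$ and $\sqrt{k}\log k$.
This holds for every prime $p$, every degree and every level $N\geq 3$ prime to $p$.
So the exponent $1/2$, found by Nicolas and Serre for elliptic modular forms modulo $2$, does not depend on the prime or on the degree.
The proof lifts forms of large weight to forms of bounded weight and $p$-power level, using Bhatt's vanishing theorem.
It then controls the Hecke operators on these lifts by the augmentation filtration of a compact $p$-adic group acting near the superspecial locus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Fix a prime $p$, a degree $g\geq 1$ and a level $N\geq 3$ prime to $p$.
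Put $d=g(g+1)/2$, $\FF=\overline{\FF}_p$ and $W=W(\FF)$.
Let $X$ be the moduli scheme over $W$ of principally polarised abelian schemes of dimension $g$ with a level $N$ structure that is symplectic up to a scalar.
Let $X^*$ be its minimal compactification.
It is normal, projective and flat over $W$, the boundary has codimension $g$ in each fibre, and the determinant $\omega$ of the Hodge bundle extends to an ample line bundle on $X^*$ \cite[V.2]{FC90}.
Write $Z$ for the normalisation of $X^*_\FF$.
The space of mod $p$ Siegel modular forms of weight $k$ is
\[ M_k:=H^0(Z,\omega^k). \]
For $g=1$ this is the space of Katz modular forms, and for $g\geq 2$ it equals $H^0(X_\FF,\omega^k)$.

Let $\cH=\bigotimes'_{\ell\nmid Np}\cH_\ell$ be the spherical Hecke ring of $\mathrm{GSp}_{2g}$ with integer coefficients.
A double coset $T$ acts by
\begin{equation}\label{hecke}
(Tf)(A)=\sum_{\phi:A\to A'}\phi^*f(A'),
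\end{equation}
where $\phi$ runs over the quasi-isogenies of type $T$.
The image of $\cH\otimes\FF$ in $\End(M_k)$ is a commutative Artinian ring.
We define the \emph{nilpotence index} $\nu(k)$ to be the least $r$ such that the $r$-th power of its radical is zero.
All implied constants below may depend on $p$, $g$ and $N$.

Only finitely many systems of eigenvalues occur in $\bigoplus_k M_k$ (\cite{Ser96}, \cite{Ghi04}), whereas $\dim M_k$ grows like $k^d$.
This leads to the following problem.

\begin{prob}\label{problem}
Determine the exponent of growth of $\nu(k)$.
\end{prob}

The earlier results concern $g=1$, where $\nu(k)\ll k$ is trivial.
For $p=2$ and level one, Nicolas and Serre \cite{NS12a} computed the index exactly.
For odd $j$, the index of $\Delta^j$ lies between $\frac12\sqrt{j}$ and $\frac32\sqrt{j}$.
Medvedovsky \cite{Med18} used linear recursions to prove bounds $O(k^\alpha)$ with $\alpha<1$ in situations of genus zero.
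For $p=3$ her exponent is $\log_9 6\approx 0.815$, and for $p=5,7$ her exponents are closer to $1$ (see the table in \cite{BS24}).
Her computations for $p=3$, and those of Boylan and Swati \cite{BS24} for $p=3,5$, suggest that the true exponent is $1/2$.
In related directions, Pan \cite{Pan20} proved that the Hecke action on overconvergent forms is analytic, and Truong \cite{Tru26} bounded the nilpotence index by $O(p^{r/2})$ on abstract mod $p$ automorphic forms for $\mathrm{GL}_2(\QQ_p)$ of level $p^r$.
For $g\geq 2$ we know of no sublinear bound in the literature.

Our main result is the following.

\begin{thm}\label{main}
For all $k\geq 2$,
\begin{equation}\label{upper}
\nu(k)\ll \sqrt{k}\,\log k .
\end{equation}
For all sufficiently large even $k$,
\begin{equation}\label{lower}
\nu(k)\gg\sqrt{k}.
\end{equation}
\end{thm}

\begin{cor}
The exponent in Problem \ref{problem} is $1/2$ for every $p$, $g$ and $N$: as $k\to\infty$ through even integers,
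\[ \frac{\log\nu(k)}{\log k}\longrightarrow\frac12 . \]
\end{cor}

Our method does not remove the factor $\log k$.
In particular it does not recover the exact formula of \cite{NS12a}.

We deduce (\ref{upper}) from two statements in characteristic zero.
Let $\bC$ be the completed algebraic closure of $W[1/p]$, with ring of integers $\cO$ and $|p|=p^{-1}$.
Let $X(p^m)\to X_\bC$ be the finite \'etale cover classifying bases $\alpha$ of $A[p^m]$ that are symplectic up to a scalar.
Let $M_w(p^m)$ be the space of sections of $\omega^w$ on $X(p^m)$, required to be holomorphic at the cusps if $g=1$.
At a $\bC$-point with good reduction, the fibre of $\omega$ has a natural $\cO$-lattice.
We write $\|F\|$ for the supremum of $|F|$ over all such points.

\begin{thm}\label{contraction}
There is an ideal $J\subset\cH$ of finite index with the following property.
For each $w\geq1$ there is an integer $c_w$ such that
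\[ \|tF\|\leq |p|\cdot\|F\| \qquad\text{for all } m\geq1,\ F\in M_w(p^m),\ t\in J^{c_wp^m}. \]
\end{thm}

Next, let $\cU_n$ be the $W$-scheme of pairs $(A,H)$, where $A$ is a point of $X$ and $H\subset A[p^n]$ is an isotropic closed subgroup scheme \'etale locally isomorphic to $\mu_{p^n}^g$.
Put $B=A/H$, and let $\omega_A,\omega_B$ be the two resulting line bundles.
The generic fibre $Y_n$ of $\cU_n$ is the Siegel variety of level $\Gamma(N)\cap\Gamma_0(p^n)$.
The special fibre is the ordinary locus $X_\FF^{\ord}$.
On it we have $B=A^{(p^n)}$, and hence $\omega_B=\omega_A^{p^n}$.
We define $\|\cdot\|$ for sections of $\omega_A^i\otimes\omega_B^j$ on $Y_n$ as above.
Let $\Sigma\subset X_\FF$ be the finite set of superspecial points described in \S\ref{jets}.

\begin{thm}\label{lifting}
There are a weight $k_0$ and a form $\eta\in M_{k_0}$ with no zero on $\Sigma$ such that the following holds.
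Let $n\geq 1$ and $1\leq b\leq p-1$, and let $f\in M_{g+1+bp^n}$ be a multiple of $\eta$.
Then $f|_{X^{\ord}_\FF}$ is the reduction of a section
\[ F\in H^0(\cU_n,\omega_A^{g+1}\otimes\omega_B^{b}) \qquad\text{with}\qquad \|F\|\leq p^{O(n)}, \]
which is holomorphic at the cusps if $g=1$.
\end{thm}

Theorem \ref{lifting} exchanges the weight $k$ for a level $p^{2m}\asymp k$.
A conjugate of $\Gamma_0(p^{2m})$ contains $\Gamma(p^m)$, so Theorem \ref{contraction} applies with $p^m\asymp\sqrt{k}$.
It has to be applied $O(m)$ times to overcome the denominators of the lift, and this produces the logarithm.
The restriction to multiples of $\eta$ is removed in \S\ref{jets} by passing to jets along $\Sigma$.
The two bounds of Theorem \ref{main} are proved in \S\ref{sec upper} and \S\ref{sec lower}.

Several ideas in the proof are due to others.
The conjugation of $\Gamma_0(p^{2m})$ was used by Marshall \cite{Mar12}.
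The augmentation ideal argument of Lemma \ref{augmentation} appears for $\mathrm{GL}_2$ in \cite[\S3]{Tru26}.
Restriction to the superspecial locus goes back to Serre \cite{Ser96} and Ghitza \cite{Ghi04}, and evaluation on a $p$-adic orbit near that locus was used by Howe \cite{How22}.
Changing the weight on a thickened stratum by a generalised Hasse invariant is a technique of Boxer \cite{Box15} and of Goldring and Koskivirta \cite{GK19}.
Lemma \ref{plus lifting} is a version of the lifting method of \cite[\S7]{BMP23}.

\section{Algebraic preliminaries}\label{algebra}

\begin{lem}\label{augmentation}
Let $E$ be a $\ZZ_p$-algebra that is free of finite rank $\delta$.
Let $G\subset E^\times$ be a subgroup, and put $G_r=G\cap(1+p^rE)$.
Let $P$ be an $\FF_p$-vector space with commuting actions of $G$ and $\cH$.
If an ideal $J\subset\cH$ kills $P^{G_2}$, then $J^{\delta p^r}$ kills $P^{G_r}$ for all $r\geq2$.
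\end{lem}

\begin{proof}
The group $U=1+p^2E$ is uniform of dimension $\delta$, and $U^{p^j}=1+p^{j+2}E$.
By \cite[Thm 7.24]{DDMS99}, the graded ring of $\FF_p[U/U^{p^j}]$ for the augmentation filtration is a quotient of $\FF_p[x_1,\dots,x_\delta]/(x_1^{p^j},\dots,x_\delta^{p^j})$.
Since $G_2/G_r$ embeds in $U/U^{p^{r-2}}$, the augmentation ideal $I$ of $\FF_p[G_2/G_r]$ satisfies $I^{\delta p^r}=0$.

If $v\in P^{G_r}$ is killed by $I^{i+1}$, then $I^iv\subset P^{G_2}$, so $Jv$ is killed by $I^i$.
The lemma follows by induction.
\end{proof}

A \emph{finite cover} of an integral scheme is a finite surjective map from an integral scheme.
For a disjoint union of integral schemes we work one component at a time.
We write $K_Z$ for the dualising sheaf of $Z$.

\begin{lem}\label{test}
Let $\Sigma\subset X_\FF$ be a finite set of closed points.
There is a section $\tau$ of a power of $\omega$ on $Z$, with no zero on $\Sigma$, such that $\tau\xi=0$ for every $j\in\ZZ$ and every $\xi\in H^d(Z,\omega^j)$ that vanishes on some finite cover of $Z$.
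\end{lem}

\begin{proof}
We may assume that $Z$ is connected.
Let $R=\bigoplus_{j\geq0}H^0(Z,\omega^j)$.
By ampleness there is a homogeneous $c\in R$ of positive degree that vanishes on $Z\smallsetminus X_\FF$ and at no point of $\Sigma$.
Then $R[1/c]$ is regular.
By the test element theorem of Hochster and Huneke \cite[Thm 3.4 and its proof]{HH89}, some power $\tau$ of $c$ has the following property.
For each non-zero $s\in R$ there are a power $q$ of $p$ and an $R$-linear map $R^{1/q}\to R$ sending $s^{1/q}$ to $\tau$.

Suppose that $\xi$ vanishes on $\pi:Z'\to Z$.
For $i$ large there is an $\cO_Z$-linear map $\pi_*\cO_{Z'}\to\omega^i$ sending $1$ to a section $s\neq0$.
Every Frobenius image $\xi^q$ also vanishes on $Z'$, so $s\xi^q=0$ for all $q$.
View $\xi$ as an element of $H^{d+1}_{R_+}(R)=\bigoplus_jH^d(Z,\omega^j)$.
It is then killed by the map induced by $R\to R^{1/q}$, $1\mapsto s^{1/q}$.
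Composing with the map $R^{1/q}\to R$ above gives $\tau\xi=0$.
\end{proof}

We need the ample case of Bhatt's vanishing theorem.

\begin{thm}[{\cite[Thm 3.1]{Bha20}}]\label{bhatt}
Let $\cY$ be an integral scheme, projective and flat over $W$ of relative dimension $d$, and let $L$ be an ample line bundle on $\cY$.
There is a finite cover $\cY'\to\cY$ such that
\[ H^i(\cY_\FF,L^{-1})\to H^i(\cY'_\FF,L^{-1}) \]
is zero for all $i<d$.
\end{thm}

For such a scheme $\cY$, duality in the top degree \cite{Kle80} gives
\[ H^0(\cY,K_{\cY/W}\otimes L)=\Hom_W(H^d(\cY,L^{-1}),W), \]
and similarly over $\FF$.
No Cohen--Macaulay hypothesis is needed for this.
There is a reduction map $K_{\cY/W}\to K_{\cY_\FF}$, which on the smooth locus is the reduction of $d$-forms.

\begin{lem}\label{plus lifting}
Let $\cY$ be a finite disjoint union of schemes as in Theorem \ref{bhatt}, let $L$ be ample on $\cY$, and let $i:Z\to\cY_\FF$ be a finite map.
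Suppose that $\varphi\in H^0(Z,K_Z\otimes i^*L)$ pairs to zero with every class in $H^d(Z,i^*L^{-1})$ that vanishes on a finite cover.
Then the trace of $\varphi$ in $H^0(\cY_\FF,K_{\cY_\FF}\otimes L)$ is the reduction of a section of $K_{\cY/W}\otimes L$.
\end{lem}

\begin{proof}
A class in $H^d(\cY,L^{-1})$ killed by $p$ is the boundary of a class in $H^{d-1}(\cY_\FF,L^{-1})$.
By Theorem \ref{bhatt} it vanishes on a finite cover.
The theorem applies again to that cover.
By induction on the order, every torsion class $\xi\in H^d(\cY,L^{-1})$ vanishes on some finite cover $\cY'$.
Then $i^*\xi$ vanishes on $Z\times_\cY\cY'$, and hence on a finite cover of $Z$.

The functional $\varphi\circ i^*:H^d(\cY,L^{-1})\to\FF$ therefore factors through the torsion-free quotient, which is a finite free $W$-module.
So it lifts to a $W$-valued functional, and duality gives the required section.
\end{proof}

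\section{Jets along the superspecial locus}\label{jets}

Let $\XX$ be the $p$-divisible group of the $g$-th power of a supersingular elliptic curve over $\FF$, with the product polarisation.
Let $S$ be the set of pairs $(x,\iota)$, where $x\in X(\FF)$ and $\iota:\XX\to A_x[p^\infty]$ is an isomorphism respecting the polarisations up to $\ZZ_p^\times$.
Let $\Sigma$ be the image of $S$ in $X(\FF)$.
It consists of superspecial points, so it is finite.
It meets every component of $X_\FF$, and it is stable under the Hecke correspondences.

Let $G\subset\End(\XX)^\times$ be the group of automorphisms respecting the polarisation up to $\ZZ_p^\times$.
It acts on $S$ on the right, with $S/G=\Sigma$.
The ring $\cH$ acts on functions on $S$ by
\begin{equation}\label{hecke on S}
(Tv)(x,\iota)=\sum_{\phi:A_x\to A_{x'}}v(x',\phi\circ\iota),
\end{equation}
and this action commutes with $G$.

\begin{lem}\label{order}
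There is an integer $c_0\geq1$ such that every non-zero $f\in M_k$ vanishes to order at most $c_0k$ at some point of $\Sigma$.
\end{lem}

\begin{proof}
Embed $Z$ in projective space by a fixed power of $\omega$.
On a component where $f\neq0$, the divisor of $f$ has degree $O(k)$.
Its multiplicity at a smooth point is at most its degree, and the component contains a point of $\Sigma$.
\end{proof}

\begin{prop}\label{reduction}
Fix $\eta\in M_{k_0}$ with no zero on $\Sigma$.
For every $k\geq1$ there is a weight $k'\ll k$ such that every element of $\cH$ that kills $\eta M_{k'-k_0}\subset M_{k'}$ also kills $M_k$.
\end{prop}

\begin{proof}
Let $\cI$ be the ideal sheaf of $\Sigma$.
Choose a power $q$ of $p$ with $c_0k<q\leq pc_0k$.
Let $\Sigma_q$ be the subscheme cut out by the $q$-th powers of the sections of $\cI$.
The Hecke correspondences are \'etale and preserve $\Sigma$, so they preserve $\Sigma_q$.
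By Lemma \ref{order}, restriction gives an injection of $\cH$-modules
\begin{equation}\label{inject}
M_k\hookrightarrow H^0(\Sigma_q,\omega^k).
\end{equation}

The group $G$ acts on the determinant of the cotangent space of $\XX$ through a character of some finite order $e_0$.
Take the $e_0$-th power of a generator of this line and transport it by $\iota$.
The result does not depend on $\iota$.
It is a nowhere vanishing section $h$ of $\omega^{e_0}$ on $\Sigma$, compatible with all the quasi-isogenies in (\ref{hecke}).
The $q$-th power of a local lift of $h$ is a well-defined section $h^q$ on $\Sigma_q$ with the same compatibility.
Multiplication by $h^q$ is therefore an isomorphism of $\cH$-modules
\begin{equation}\label{period}
H^0(\Sigma_q,\omega^j)\simeq H^0(\Sigma_q,\omega^{j+e_0q}).
\end{equation}

Choose $e$ such that $M_j$ surjects onto $H^0(Z,\omega^j/\cI^2\omega^j)$ for all $j\geq e$.
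For $x\in\Sigma$, choose $s_x\in M_e$ that is non-zero at $x$ and vanishes on the rest of $\Sigma$.
Choose also $s_{x,1},\dots,s_{x,d}\in M_e$ such that the $s_{x,i}/s_x$ are local parameters at $x$.
The products
\[ s_x^{(d+1)q-\sum_i\mu_i}\prod_{i=1}^d s_{x,i}^{\mu_i}\qquad(x\in\Sigma,\ 0\leq\mu_i<q) \]
restrict to a basis of $H^0(\Sigma_q,\omega^{e(d+1)q})$.
In every weight $j\geq e$ there is a form with no zero on $\Sigma$.
It follows that
\begin{equation}\label{surject}
\eta M_{k'-k_0}\to H^0(\Sigma_q,\omega^{k'})
\end{equation}
is surjective as soon as $k'\geq k_0+e(d+1)q+e$.

Take the least such $k'$ with $k'\equiv k \pmod{e_0q}$.
Then $k'\ll k$.
An element of $\cH$ that kills the source of (\ref{surject}) kills its target.
By (\ref{period}) and (\ref{inject}), it kills $M_k$.
\end{proof}

\section{Hecke operators in $p$-power level}\label{level}

This section proves Theorem \ref{contraction}.
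Let $\cD\subset X(\cO)$ be the set of points whose reduction modulo $p$ factors through the reduced scheme $\Sigma$.
In local coordinates $u_1,\dots,u_d$ over $W$, it is the union of the polydiscs $|u_i|\leq|p|$ around the points of $\Sigma$.
For $F\in M_w(p^m)$, let $\|F\|_\cD$ be the supremum of $|F|$ over the points lying above $\cD$.
The constant in the next lemma does not depend on the level.

\begin{lem}\label{remez}
For all $m\geq0$ and $F\in M_w(p^m)$, the norm $\|F\|$ is finite and
\[ \|F\|\leq p^{c_0w}\|F\|_\cD . \]
\end{lem}

\begin{proof}
First let $m=0$ and $F\neq0$.
Scale $F$ so that it is a primitive vector of the finite free $\cO$-module $H^0(X^*_\cO,\omega^w)$.
Then $\|F\|\leq1$.
The scheme $X^*_\FF$ is reduced, because it is generically smooth and is a Cartier divisor in a normal scheme.
So $F$ reduces to a non-zero element of $M_w$.
By Lemma \ref{order}, at some point of $\Sigma$ the Taylor series of $F$ has a unit coefficient in degree at most $c_0w$.
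Hence $\|F\|_\cD\geq|p|^{c_0w}$.

In general, let $t^r+a_1t^{r-1}+\dots+a_r$ be the characteristic polynomial of $F$ for the cover $X(p^m)\to X_\bC$.
Then $a_i\in M_{wi}(1)$.
Over each point of $X(\cO)$, the largest value of $|F|$ is $\max_i|a_i|^{1/i}$.
Therefore
\[ \|F\|=\max_i\|a_i\|^{1/i}\leq\max_i\bigl(p^{c_0wi}\|a_i\|_\cD\bigr)^{1/i}=p^{c_0w}\|F\|_\cD. \qedhere \]
\end{proof}

We now view $F$ as a $\bC$-valued function of triples $(A,\alpha,e)$.
Here $A\in X(\cO)$, $\alpha$ is a level $p^m$ structure, and $e$ is an $\cO$-basis of $\omega_A$.
The components of $\alpha$ are elements of $A(\cO)$, so they can be reduced modulo powers of $p$.

\begin{lem}\label{schwarz}
Let $a\geq2$.
Suppose that $A\equiv A'\pmod{p^{m+2+a}}$ as points of $X$, and that $\alpha\equiv\alpha'$ and $e\equiv e'\pmod{p^a}$.
Then, for all $F\in M_w(p^m)$,
\[ |F(A,\alpha,e)-F(A',\alpha',e')|\leq|p|^a\|F\|. \]
\end{lem}

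\begin{proof}
In local coordinates at their common reduction, $A$ and $A'$ are given by $u$ and $u+p^{m+2+a}v$ with $v\in\cO^d$.
Let $R=\cO\langle z\rangle$, and let $\cA$ be the abelian scheme over $R$ given by $u+p^{m+2}zv$.
Its fibres at $z=0$ and $z=p^a$ are $A$ and $A'$.
Modulo $p^{m+2}$ it is the constant family $A$.

For $j\geq2$, the logarithm identifies the kernel $\cA_j$ of $\cA(R)\to\cA(R/p^j)$ with $p^j\Lie(\cA)$.
In particular $\cA_{m+2}=p^m\cA_2$.
Let $P$ be a component of $\alpha$.
By smoothness, the constant section $P$ modulo $p^{m+2}$ lifts to some $Q\in\cA(R)$.
Then $p^mQ\in\cA_{m+2}$, so $p^mQ=p^mQ'$ with $Q'\in\cA_2$.
The section $\widetilde P=Q-Q'$ is killed by $p^m$ and is congruent to $P$ modulo $p^2$.

On each fibre, the kernel of reduction modulo $p^2$ is torsion-free.
So $\widetilde P$ specialises to $P$ at $z=0$, and to the corresponding component of $\alpha'$ at $z=p^a$.
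Since $\mathrm{Spec}\,R[1/p]$ is connected, the sections $\widetilde P$ form a level structure $\widetilde\alpha$ over $R[1/p]$.

Trivialise $\omega$ on the formal neighbourhood and rescale by a constant.
This gives a basis $\widetilde e$ of $\omega_\cA$ with $\widetilde e(0)=e$, and then $e'\in(1+p^a\cO)\,\widetilde e(p^a)$.
The function $F(\cA,\widetilde\alpha,\widetilde e)\in\bC\langle z\rangle$ has Gauss norm at most $\|F\|$.
Its values at $0$ and $p^a$ therefore differ by at most $|p|^a\|F\|$.
Replacing $\widetilde e(p^a)$ by $e'$ changes the second value by at most the same amount.
\end{proof}

Let $\Omega_m$ be the set of quadruples $y=(\cG,\rho,\alpha,e)$, where
\begin{itemize}
\item $\cG$ is a $p$-divisible group over $\cO$;
\item $\rho:\XX_{\cO/p}\to\cG_{\cO/p}$ is an isomorphism under which the polarisation of $\XX$ lifts to $\cG$;
\item $\alpha$ is a level $p^m$ structure on $\cG$;
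\item $e$ is a basis of the determinant of the cotangent space of $\cG$.
\end{itemize}
Let $s=(x,\iota)\in S$ and $y\in\Omega_m$.
The Serre--Tate theorem \cite[Thm 1.2.1]{Kat81}, applied to $\rho\circ\iota^{-1}$, gives a lift of $A_x\otimes\cO/p$ with $p$-divisible group $\cG$.
Together with $\alpha$ and $e$, this is a triple $[s,y]$ lying above $\cD$.
Every triple above $\cD$ arises in this way.

Define $F_y:S\to\bC$ by $F_y(s)=F([s,y])$.
A prime-to-$p$ quasi-isogeny induces an isomorphism of $p$-divisible groups, so it changes $s$ and leaves $y$ fixed.
With the action (\ref{hecke on S}) we therefore have
\begin{equation}\label{evaluation}
(tF)_y=t(F_y)\quad(t\in\cH),\qquad \|F\|_\cD=\sup_{s,y}|F_y(s)|.
\end{equation}
Put $G_r=G\cap(1+p^r\End(\XX))$.

\begin{lem}\label{continuity}
Let $a\geq2$ and $r=m+2a+2$.
For all $F\in M_w(p^m)$, $y\in\Omega_m$, $s\in S$ and $\gamma\in G_r$,
\[ |F_y(s\gamma)-F_y(s)|\leq|p|^a\|F\|. \]
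\end{lem}

\begin{proof}
We use Drinfeld's rigidity argument \cite[\S1.1]{Kat81}.
If $\beta$ is an endomorphism of $\cG_{\cO/p^j}$ with $j\geq1$, then $p\beta$ lifts to $\cG_{\cO/p^{j+1}}$.
Indeed, for an $\cO/p^{j+1}$-algebra $R$, the map $\cG(R)\to\cG(R/p^j)$ is surjective, and its kernel $\Lie(\cG)\otimes p^jR$ is killed by $p$.
So we may send a point to $p$ times any lift of the image under $\beta$ of its reduction.
Lifts of endomorphisms are unique.
By induction, $p^{j-1}\beta$ lifts to $\cG_{\cO/p^j}$ for every endomorphism $\beta$ of $\cG_{\cO/p}$.

Write $\rho\gamma\rho^{-1}=1+p^r\beta$.
Since $r\geq m+1+a$, this lifts to an automorphism $\widetilde\gamma$ of $\cG$ modulo $p^{m+2+a}$.
By the Serre--Tate theorem, the points of $X$ underlying $[s,y]$ and $[s\gamma,y]$ are congruent modulo $p^{m+2+a}$.
The resulting identification acts on $\cG$ through $\widetilde\gamma^{\pm1}$.

Modulo $p^a$, the endomorphism $\widetilde\gamma-1$ is divisible by $p^{r-a+1}$, and $r-a+1\geq m+a$.
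So $\widetilde\gamma$ fixes $\alpha$ and $e$ modulo $p^a$.
Now apply Lemma \ref{schwarz}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{contraction}]
Let $J$ be the annihilator in $\cH$ of the space of functions $S/G_2\to\FF_p$.
The set $S/G_2$ is finite, so $J$ has finite index.
Lemma \ref{augmentation} applies with $E=\End(\XX)$ and $\delta=4g^2$.
It shows that $J^{\delta p^r}$ kills all functions $S/G_r\to\FF_p$.
Filtering by powers of $p$, we see that $J^{a\delta p^r}$ kills all functions $S/G_r\to\cO/p^a$.

Take $a=c_0w+1$, $r=m+2a+2$ and $c_w=a\delta p^{2a+2}$, so that $c_wp^m=a\delta p^r$.
Let $t\in J^{c_wp^m}$ and suppose that $\|F\|\leq1$.
By Lemma \ref{continuity}, each $F_y$ reduces to a function $S/G_r\to\cO/p^a$.
Hence $\|tF\|_\cD\leq|p|^a$ by (\ref{evaluation}).
Lemma \ref{remez} then gives $\|tF\|\leq|p|$.
The general case follows by scaling.
\end{proof}

\section{Exchanging weight for level}\label{exchange}

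Let $\pi_A,\pi_B:\cU_n\to X$ send $(A,H)$ to $A$ and to $B$.
Here $B$ carries the level structure induced from $A$, and the principal polarisation whose pullback under $\psi:A\to B$ is $p^n$ times that of $A$.
Subgroups of multiplicative type deform uniquely, so $\pi_A$ is \'etale.
Thus $\cU_n$ is smooth over $W$, and the Kodaira--Spencer isomorphism gives
\begin{equation}\label{KS}
\Omega^d_{\cU_n/W}\simeq\omega_A^{g+1}.
\end{equation}
The map $\pi_B$ is finite \'etale on the generic fibre.
On the special fibre it is the $n$-th power of the Frobenius endomorphism coming from the model of $X_\FF$ over $\FF_p$.

Let $\cY_n$ be the normalisation of $X^*$ in $Y_n$ along $\pi_B$.
It is finite over $X^*$, so $\omega_B$ extends to an ample line bundle on it.
By Zariski's main theorem, $\cU_n$ is an open subscheme of $\cY_n$.

Consider the closure of $X^{\ord}_\FF$ in $\cY_n$.
It is finite over $X^*_\FF$, and the extension of function fields is given by the $n$-th power of Frobenius.
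Its normalisation is therefore $Z$.
We obtain a finite map
\begin{equation}\label{component}
i:Z\to(\cY_n)_\FF\qquad\text{with}\qquad i^*\omega_B=\omega^{p^n},
\end{equation}
which is an isomorphism over the special fibre of $\cU_n$.

\begin{lem}\label{different}
Let $F$ be a section of $K_{\cY_n/W}\otimes\omega_B^b$, viewed on $\cU_n$ as a section of $\omega_A^{g+1}\otimes\omega_B^b$ through (\ref{KS}).
Then $\|F\|\leq p^{O(n)}$.
\end{lem}

\begin{proof}
Let $\cY_n^\circ\subset\cY_n$ be the preimage of $X$.
On it, $K_{\cY_n/W}$ is the product of $\pi_B^*\Omega^d_{X/W}$ with the inverse different of $\cY_n^\circ\to X$.
We claim that $p^{n(g^2+1)}$ multiplies the inverse different into the structure sheaf.
By normality it suffices to check this over the strict henselisation $R$ of $X$ at a generic point of $X_\FF$.

Over $R$ the universal abelian scheme has ordinary reduction.
So its $p^n$-torsion is an extension of $(\ZZ/p^n)^g$ by $\mu_{p^n}^g$.
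By Kummer theory this extension is described by $g^2$ units $q_{ij}\in R^\times$.
Put
\[ R'=R[t_0,t_{ij}]/(t_0^{p^n}-1,\ t_{ij}^{p^n}-q_{ij}). \]
The $p^n$-torsion is rational over every field factor of $R'[1/p]$.
The fibre of $\pi_B$ over $R[1/p]$ parametrises subgroups of this torsion, so each of its residue fields embeds in such a factor.
The trace dual of $R'$ is $p^{-n(g^2+1)}R'$.
It contains the inverse different of the normalisation of $R'$.
By transitivity of the trace, the inverse different of a field factor contains that of each of its subextensions.
This proves the claim.

Thus $p^{n(g^2+1)}F$ is a regular section of $\pi_B^*\Omega^d_{X/W}\otimes\omega_B^b\simeq\omega_B^{g+1+b}$ on $\cY_n^\circ$.
Every point of $Y_n(\bC)$ with good reduction extends to an $\cO$-point of $\cY_n^\circ$.
It remains to compare the lattices $\omega_A^{g+1}$ and $\omega_B^{g+1}$ in the fibre of $\Omega^d_{Y_n}$ at such a point.

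For invariant differentials $x,y$ on $B$, the Gauss--Manin connection satisfies
\[ \langle\psi^*x,\nabla\psi^*y\rangle_A=p^n\langle x,\nabla y\rangle_B. \]
So the two Kodaira--Spencer maps differ by $p^{-nd}(\psi^*)^{\otimes(g+1)}$ in the top degree.
The map $\psi^*:\omega_B\to\omega_A$ has absolute value between $|p|^{ng}$ and $1$, because $p^n$ factors through $\psi$.
Hence the two lattices differ by a factor $p^{O(n)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lifting}]
For some $j$ there is a section $\eta_0$ of $K_Z\otimes\omega^j$ with no zero on $\Sigma$.
Let $\tau$ be as in Lemma \ref{test}, and put $\eta=\tau\eta_0$.
By the Kodaira--Spencer isomorphism, $\eta$ is an element of some $M_{k_0}$.
It has no zero on $\Sigma$, and it does not depend on $n$.

Take $L=\omega_B^b$ on $\cY_n$.
By (\ref{component}), a multiple $f\in M_{g+1+bp^n}$ of $\eta$ is a section of $K_Z\otimes i^*L$.
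It has the form $\tau\varphi'$, where $\varphi'$ is a section of a twist of $K_Z$.
If $\xi\in H^d(Z,i^*L^{-1})$ vanishes on a finite cover, then
\[ \langle f,\xi\rangle=\langle\varphi',\tau\xi\rangle=0. \]
Lemma \ref{plus lifting} therefore gives a section $F$ of $K_{\cY_n/W}\otimes L$ whose reduction is the trace of $f$ along $i$.
On $\cU_n$ this says that $F$ reduces to $f|_{X_\FF^{\ord}}$.
The bound for $\|F\|$ is Lemma \ref{different}.
If $g=1$, then $F$ is a section of $\Omega^1\otimes\omega_B^b$ on the complete generic fibre of $\cY_n$, so it is holomorphic at the cusps.
\end{proof}

\section{The upper bound}\label{sec upper}

We first transfer Theorem \ref{contraction} to level $\Gamma_0(p^{2m})$.

\begin{prop}\label{gamma0}
There is an integer $c_1$ with the following property.
Let $1\leq b\leq p-1$ and $m,s\geq1$.
Let $F$ be a section of $\omega_A^{g+1}\otimes\omega_B^b$ on $Y_{2m}$, holomorphic at the cusps if $g=1$.
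Then
\[ \|tF\|\leq p^{c_1m-s}\|F\|\qquad\text{for all } t\in J^{c_1sp^m}. \]
\end{prop}

\begin{proof}
Let $(D,\alpha)$ be a point of $X(p^m)$.
The basis $\alpha$ splits $D[p^m]$ into two isotropic subgroups $H_1$ and $H_2$, each isomorphic to $(\ZZ/p^m)^g$.
Put $A=D/H_1$ and $B=D/H_2$.
The composite
\[ A\to D/D[p^m]\simeq D\to B \]
has isotropic kernel $H\simeq(\ZZ/p^{2m})^g$.
We transport the level $N$ structure along these two arrows.
This defines a map $X(p^m)\to (Y_{2m})_\bC$ commuting with the Hecke correspondences.
It is surjective: given $(A,H)$, take $D=A/H[p^m]$, and let $H_1$ and $H_2$ be the images of $A[p^m]$ and $H$.

Pullback along $D\to A$ and $D\to B$ identifies $\omega_A^{g+1}\otimes\omega_B^b$ with $\omega_D^w$, where $w=g+1+b\leq g+p$.
This identification commutes with $\cH$, and it changes norms by a factor of at most $p^{mgw}$.
Now apply Theorem \ref{contraction} $s$ times.
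\end{proof}

\begin{proof}[Proof of (\ref{upper})]
Let $\eta$ be as in Theorem \ref{lifting}, and let $k'\ll k$ be given by Proposition \ref{reduction}.
Let $m\geq1$ be the least integer with $p^{2m}\geq k'$.
Then $p^m\ll\sqrt{k}$ and $m\ll\log k$.
Choose $1\leq b\leq p-1$ with $g+1+b\equiv k'\pmod{p-1}$, and write
\[ g+1+bp^{2m}=k'+(p-1)j,\qquad j\geq0. \]

Let $f\in\eta M_{k'-k_0}$, and let $\Ha\in M_{p-1}$ be the Hasse invariant.
By Theorem \ref{lifting}, $\Ha^jf$ lifts to a section $F$ on $\cU_{2m}$ with $\|F\|\leq p^{O(m)}$.
By Proposition \ref{gamma0} there is an integer $r\ll mp^m$, independent of $f$, such that $\|tF\|<1$ for all $t\in J^r$.
The section $tF$ is regular on $\cU_{2m}$, and every $\FF$-point of $\cU_{2m}$ lifts to a $W$-point.
So $tF$ reduces to zero.

The identification $\omega_B=\omega_A^{p^{2m}}$ on $X_\FF^{\ord}$ is compatible with prime-to-$p$ quasi-isogenies, and so is $\Ha$.
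The reduction of $tF$ is therefore $\Ha^j\cdot tf$.
Since $\Ha$ is invertible on the dense open set $X_\FF^{\ord}$, we get $tf=0$.
By Proposition \ref{reduction}, $J^r$ kills $M_k$.

Finally, $(\cH/J)\otimes\FF$ is a fixed Artinian ring.
So a fixed power of the radical of the Hecke algebra of $M_k$ lies in the ideal generated by $J$.
Hence $\nu(k)\ll r\ll\sqrt{k}\log k$.
\end{proof}

\section{The lower bound}\label{sec lower}

We begin in degree one, where the argument combines known results on mod $p$ Hecke algebras.
Let $\widetilde M_k$ be the space of reductions modulo $p$ of elliptic modular forms of level one and weight $k$.

\begin{prop}\label{degree one}
For every large even $k$ there are a prime $\ell\equiv1\pmod N$ with $\ell\neq p$, a scalar $a_\ell\in\FF_p$ and a Hecke-stable subspace $V_k\subset\widetilde M_k$ on which $T_\ell-a_\ell$ is nilpotent of index $\gg\sqrt{k}$.
\end{prop}

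\begin{proof}
Suppose first that $p\geq5$.
Fix the class of $k$ modulo $p-1$, and write $k\equiv2+2a$ with $a\geq 0$.
Let $\chi$ be the mod $p$ cyclotomic character.
The form $f_0=\theta^aE_{p+1}$ is a non-constant eigenform in this class of weights.
Its eigenvalues are $a_\ell=\ell^a(1+\ell)$, and its Galois representation is $\chi^a\oplus\chi^{a+1}$.
Let $V_k\subset\widetilde M_k$ be the corresponding generalised eigenspace.
Let $(\mathbb{T},\fm)$ be the inverse limit of the algebras generated by the $T_\ell$, $\ell\neq p$, on the $V_k$.

For $k>p+1$, the Hecke module $\widetilde M_k/\widetilde M_{k-p+1}$ depends only on $k$ modulo $p^2-1$ \cite{Ser96}.
So $\dim V_k=\gamma k+O(1)$ for some $\gamma$.
We have $\gamma>0$, because the forms $f_0^{p^j}$ are linearly independent and have the same eigenvalues as $f_0$.

Consider the map
\begin{equation}\label{pairing}
V_k\to\Hom(\mathbb{T},\FF_p),\qquad f\mapsto\bigl(t\mapsto a_1(tf)\bigr),
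\end{equation}
where $a_1$ denotes the first Fourier coefficient.
A form in its kernel has Fourier expansion supported on multiples of $p$.
It is therefore the $p$-th power of a form of filtration at most $k/p$ in the same generalised eigenspace \cite[\S2.2]{Ser73}.
Hence the image of (\ref{pairing}) has dimension at least $\gamma(1-1/p)k-O(1)$.

The ring $\mathbb{T}$ is topologically generated by the values of a pseudocharacter of the Galois group $G_{\QQ,p}$ unramified outside $p\infty$.
This pseudocharacter deforms $\chi^a+\chi^{a+1}$ and has constant determinant \cite{BK15}.
Bella\"iche's computation of the tangent space \cite[Thm A]{Bel12} gives
\[ \dim\fm/\fm^2\leq h^1(1)+h^1(\chi)\,h^1(\chi^{-1}),\qquad h^1(\cdot)=\dim H^1(G_{\QQ,p},\cdot). \]
We have $h^1(1)=1$ by class field theory and $h^1(\chi)=1$ by Kummer theory.
The $\chi^{-1}$-part of the $p$-class group of $\QQ(\mu_p)$ vanishes by Herbrand's theorem, because $B_2=1/6$.
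The $\chi^{-1}$-part of the principal local units is a cyclic $\ZZ_p$-module.
So $h^1(\chi^{-1})\leq1$, and $\mathbb{T}$ is a quotient of $\FF_p[[x,y]]$.

For $p=2,3$, let $V_k$ be spanned by the $\Delta^j$ with $p\nmid j$ and $j\leq k/12-1$, and define $\mathbb{T}$ in the same way.
This space is Hecke-stable, the map (\ref{pairing}) is injective, and $\mathbb{T}\simeq\FF_p[[x,y]]$ (\cite{NS12b}, \cite[\S5]{Med18}).
Let $a_\ell$ be the residue of $T_\ell$.

In all cases, if $\fm^r$ kills $V_k$ then
\[ k\ll\dim\mathbb{T}/\fm^r\leq r(r+1)/2. \]
The assignment $\mathrm{Frob}_\ell\mapsto T_\ell$ extends to a continuous function on $G_{\QQ,p}$.
The field $\QQ(\mu_N)$ is linearly disjoint from every extension unramified outside $p\infty$.
By Chebotarev's theorem, the $T_\ell-a_\ell$ with $\ell\equiv1\pmod N$ therefore generate $\fm$, and two of them suffice.
One of these two has nilpotence index $\gg\sqrt{k}$ on $V_k$.
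\end{proof}

\begin{proof}[Proof of (\ref{lower})]
For $g=1$ this is Proposition \ref{degree one}, so let $g\geq2$.
By \cite[V.2.5]{FC90}, the boundary of $X^*$ contains the modular curve of level $N$ as a stratum.
Restriction to this stratum is the iterated Siegel operator $\Phi$.
The complete modular curve over $\FF$ maps finitely and birationally onto the closure of the stratum in $X^*_\FF$.

Let $M_k'\subset M_k$ be the space of reductions of sections of $\omega^k$ on $X^*$.
For large $k$, ampleness shows that $M_k'$ surjects onto the sections of $\omega^k$ on that closure.
So $\Phi(M'_k)$ has bounded codimension in the space of mod $p$ forms of weight $k$ on the modular curve.

Take $\ell$ and $V_k$ from Proposition \ref{degree one}.
The Zharkovskaya relation \cite[Ch.~4, \S2]{AZ95} states that $\Phi$ intertwines $\cH_\ell$ with the degree one Hecke ring, through a homomorphism defined over $\ZZ[1/\ell]$.
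In Satake coordinates this homomorphism sets $g-1$ of the variables equal to powers of $\ell$.
A Laurent polynomial satisfies a monic equation over the Weyl group invariants whose degree is the order of the Weyl group.
So $T_\ell$ satisfies a monic equation of degree $\kappa=2^gg!$ over the image of $\cH_\ell\otimes\FF$.

Let $(R,\fn)$ be the image of $\cH_\ell\otimes\FF$ in $\End(V_k\otimes\FF)$.
It is a local ring, since it consists of polynomials in the nilpotent operator $x=T_\ell-a_\ell$.
The $R$-submodule $\Phi(M'_k)\cap(V_k\otimes\FF)$ is a subquotient of $M_k$, and it has bounded codimension in $V_k\otimes\FF$.
Hence $\fn^{\nu(k)+O(1)}=0$.
The algebra $R[x]/\fn R[x]$ has dimension at most $\kappa$, so $x^\kappa\in\fn R[x]$.
Therefore
\[ x^{\kappa(\nu(k)+O(1))}=0. \]
Proposition \ref{degree one} now gives $\nu(k)\gg\sqrt{k}$.
This completes the proof of Theorem \ref{main}.
\end{proof}

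\end{document}
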